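# Random walk on causal triangulations: logarithmic subdiffusivity and a scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study simple random walk on the uniform infinite causal triangulation and on critical causal maps with exponential offspring tails. The effective resistance from the root to distance $r$ is almost surely asymptotic to a constant times $(\log r)^2$. After $n$ steps the walk is at distance of order $\sqrt{n/\log n}$, and its return probability has order $(\log n)/n$. Its rescaled distance from the root converges to an explicit diffusion in a squared Bessel environment.

## 1. Introduction

Let $\mu$ be an offspring law with mean $1$, variance $\sigma^2>0$ and a finite exponential moment. Take the $\mu$-Galton–Watson plane tree conditioned to survive, with root $\rho$ and $Z_t$ vertices at level $t$. The *causal map* is obtained by joining the vertices of each level in a cycle. The *causal triangulation* has one more edge per vertex: if the vertices $0,1,\dots$ of a level have $\xi_0,\xi_1,\dots$ children, then vertex $i$ is also joined to vertex number $\xi_0+\dots+\xi_i$ of the next level, cyclically. For geometric $\mu$ this is the uniform infinite causal triangulation, the infinite-volume form of the two-dimensional Lorentzian quantum gravity of Ambjørn and Loll [AL].

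Let $G$ be either graph. Write $\bar d$ for its mean degree ($4$ or $6$), $|x|$ for the distance from $\rho$ to $x$, and $R[s,t]$ for the effective resistance between levels $s$ and $t$. Let $(S_n)$ be simple random walk from $\rho$, with transition probabilities $p_n$.

### Previous results

Durhuus, Jonsson and Wheater [DJW] proved recurrence of the uniform infinite causal triangulation by collapsing each level to a point. This comparison gives $\mathbb E R[0,r]\ge c\log r$. To my knowledge the best other bounds are those of Curien, Hutchcroft and Nachmias [CHN]:
$$R[0,r]\le e^{C\sqrt{\log r}},\qquad \frac1{n(\log n)^{C}}\le p_{2n}(\rho,\rho)\le \frac{e^{C\sqrt{\log n}}}n,\qquad |S_n|=n^{1/2+o(1)} .$$
They also showed that the diameter of level $r$ in $G$ is at least $re^{-C\sqrt{\log r}}$ and is $o(r)$, with no rate. Much more is known about walks on maps in the Liouville universality classes (see for example [GM, H]), but those results do not cover causal maps.

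### The theorem

Let $\mathcal Z_y=\frac{\sigma^2}4|B_y|^2$, where $B$ is four-dimensional Brownian motion from $0$. Given $\mathcal Z$, let $\mathcal Y$ be the diffusion started at $0$ with generator
$$\frac1{2\mathcal Z_y}\frac d{dy}\Big(\mathcal Z_y\frac d{dy}\Big).$$
Almost surely $\int dy/\mathcal Z_y$ diverges at $0$ and at $\infty$, and $\int_0^1y\,dy/\mathcal Z_y<\infty$. So $0$ is an entrance boundary, and $\mathcal Y$ neither returns to $0$ nor explodes.

**Theorem.** *There is a constant $K\in(0,\infty)$, depending only on $\mu$ and the choice of graph, such that the following hold.*

**(a)** *Almost surely,*
$$R[0,r]\sim \frac{(\log r)^2}{2\pi K}.$$

**(b)** *With $n_r=\dfrac{\bar d\sigma^2}{4\pi K}\,r^2\log r$,*
$$\big(r^{-1}|S_{\lfloor Tn_r\rfloor}|\big)_{T\ge0}\ \Longrightarrow\ (\mathcal Y_T)_{T\ge0}$$
*in the locally uniform topology. More precisely, the profile $(Z_{\lfloor ry\rfloor}/r)_{y\ge 0}$ and the conditional law of the left side given $G$ converge jointly in distribution to $\mathcal Z$ and the conditional law of $\mathcal Y$ given $\mathcal Z$.*

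**(c)** *The random variables $\frac n{\log n}\,p_{2n}(\rho,\rho)$, $n\ge2$, are tight in $(0,\infty)$.*

**(d)** *The diameter of level $r$ in $G$ is $O_{\mathbb P}(r/\sqrt{\log r})$.*

Thus the walk is subdiffusive. Collapsing the levels predicts the right limiting diffusion, but it misses a factor $\log r$ in both the resistance and the time scale.

I assume an exponential moment, whereas [CHN] needs only finite variance. I do not identify $K$, and I do not claim that (d) is sharp.

### Method

A strip of $\ell$ levels turns out to behave electrically like a flat cylinder of conductivity $K$ and some height $h(\ell)$. The genealogy maps its bottom to its top by the identity plus, roughly, a Brownian motion of variance $\sigma^2\ell$ per unit length. Gluing flat cylinders along such a map adds to their height a multiple of the squared $H^{1/2}$ norm of that Brownian motion, which diverges logarithmically. This suggests
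$$h(M\ell)\approx M\Big(h(\ell)+\frac{\sigma^2\ell}{2\pi}\log M\Big),\qquad\text{so}\qquad h(\ell)\approx\frac{\sigma^2}{2\pi}\ell\log\ell .$$
Sections 2–3 prove an inequality of this form for very wide strips, with summable errors. Section 4 uses the dual graph to show $K>0$. Section 5 passes to narrow strips, and Sections 6–7 treat $G$.

The scale-by-scale strategy is inspired by work on diffusion in a critically correlated drift [CMOW, ABK]. The decomposition into strips and blocks comes from [CHN]. Section 5 borrows two standard ideas from elliptic theory: Widman's hole filling, and the additivity defect used in homogenization by Armstrong and Smart.

### Standard facts

**(F1)** Given the first $t$ levels, with $Z_t=L$, the next $\ell$ levels have the law of $L$ independent Galton–Watson trees weighted by $Z_{t+\ell}/L$. Hence $Z$ is a submartingale with $\mathbb EZ_t=1+\sigma^2t$, and $\mathbb E[1/Z_t]\le C/t$ by Kolmogorov's survival estimate.

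**(F2)** Almost surely $t(\log t)^{-C}\le Z_t\le t(\log t)^C$ for large $t$ [CHN, Lemma 3].

**(F3)** $(Z_{\lfloor ry\rfloor}/r)_{y\ge0}\Rightarrow\mathcal Z$ locally uniformly. This is the diffusion limit of the critical branching process with immigration $Z-1$ [WW]; see also [SYZ].

Constants $c,C$ may change from line to line. Harmless integer parts are omitted.

## 2. Strips

An *$(L,\ell)$-strip* consists of $L$ independent unconditioned Galton–Watson trees in cyclic order, cut at height $\ell$, with the additional edges described above. A *rail* is an ancestral line from the bottom to the top. No edge or face crosses a rail.

A strip carries two networks.

- The *primal* network has unit conductances, except for conductance $1/2$ on the top and bottom cycles.
- The *dual* network has as vertices the faces of the strip and the midpoints of horizontal edges. Faces sharing a non-horizontal edge are joined with conductance $1$. A face is joined to the midpoints of its horizontal edges with conductance $2$.

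The energy $\mathcal E(f)=\sum_ec_e(\nabla f(e))^2$ is then additive when strips are stacked. Let $\mathsf C$ and $\mathsf C^*$ be the primal and dual conductances between bottom and top. Testing with a linear function of the height gives
$$\mathsf C,\ \mathsf C^*\le C\ell^{-2}\,\#\{\text{vertices}\}.\tag{1}$$

**Lemma 1.** *There are numbers $\kappa(\ell)$ with $|\mathbb E\mathsf C-L\kappa(\ell)|\le C\ell$ for all $L,\ell$. For $\ell'\le\ell$ they satisfy $\ell\kappa(\ell)\le\ell'\kappa(\ell')+C\ell'/\ell$.*

*Proof.* Cut the cycle of trees into two arcs and close up each arc. This changes $O(\ell)$ edges in expectation: the non-horizontal edges that leave an arc at a given level start at its last vertex with children or at later vertices. Each changed edge alters $\mathsf C$ by at most $1$. So $L\mapsto\mathbb E\mathsf C$ is additive up to $C\ell$, which gives the first claim. Concatenating potentials shows that $\ell^2\kappa(\ell)$ is subadditive, and $\ell\kappa(\ell)\le C$ by (1). ∎

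From now on $\ell$ is large, and
$$\lambda=\log\ell,\qquad v=\sigma^2\ell,\qquad h=h(\ell)=\frac{v\lambda}{2\pi},\qquad w=\ell\lambda^{3/2},\qquad\eta=\lambda^{-1/5}.$$
*Negligible* means $O(\ell^{-A})$ for every $A$.

For a Galton–Watson process $N_t$ started from $r$ and for small $|\theta|$, the process $\exp(\theta(N_t-r)-C\theta^2\sum_{u<t}N_u)$ is a supermartingale. Optional stopping gives
$$\mathbb P\Big(\max_{t\le\ell}|N_t-r|\ge x\Big)\le2\exp\Big(-\frac{cx^2}{\ell(r+x)}\Big).\tag{2}$$

In the rest of this section $\ell^{30}\le L\le\ell^{10^4}$. A strip is *regular* if, for every $r$, every arc of $r$ consecutive trees has within $\eta\sqrt{w(r+w)}$ of $r$ vertices at every level. Since $\eta^2w/\ell=\lambda^{11/10}$, irregularity has negligible probability.

**Coordinates.** On the universal cover, label the bottom vertices and the top vertices by consecutive integers, with independent uniformly chosen origins. Midpoints get half-integer positions. Let $\gamma^0$ be the continuous nondecreasing function, linear between integers, such that tree $i$ has top vertices $\gamma^0(i),\dots,\gamma^0(i+1)-1$. With independent uniform *shifts* $U,U'\in[0,1]$, put
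$$\gamma(x)=\gamma^0(x+U)-U',\qquad\psi(x)=\frac1w\int_{-w/2}^{w/2}\gamma(x+r)\,dr .$$
On a regular strip $|\psi'-1|\le C\eta$.

In either network of a regular strip, define two energy minimizers.

- $Y$ equals $0$ on the bottom and $h$ on the top. Thus $0\le Y\le h$.
- $X$ is defined on the cover and increases by $L$ over a period. It equals $x$ at bottom position $x$, and $\psi^{-1}(x)$ at top position $x$. Its energy is taken over one period.

Set
$$a_X(\ell)=\max_{\ell^{30}\le L\le2\ell^{30}}\frac{\mathbb E[\mathcal E(X);\ \text{regular}]}{Lh},$$
and define $a_Y(\ell)$ in the same way. Let $\iota(x)$ be the label of the root of the tree containing $x$. For a dual vertex, use an incident primal vertex.

**Lemma 2.** *On a regular strip, $|X-\iota|\le\ell^9$ and all the energies above are bounded by a power of $\ell$. For $\ell^{30}\le L\le\ell^{10^4}$,*
$$\mathbb E[\mathcal E(X);\ \text{regular}]\le(a_X+1/\ell)Lh,$$
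*and likewise for $Y$.*

*Proof.* Any $w$ consecutive trees contain a rail. So $\iota$ changes by at most $Cw$ along an edge, and $|X-\iota|\le Cw$ on the boundary. A range of $\iota$ of length $Cw$ contains at most $\ell^3$ vertices and edges, and every vertex is joined to the bottom within such a range.

Hence $\sum_x\deg(x)f(x)^2\le C\ell^6\mathcal E(f)$ whenever $f$ vanishes on the bottom. The walk killed on the boundary therefore has spectral gap at least $c\ell^{-6}$, and mean lifetime at most $\ell^7$ from any vertex. Since $X$ is harmonic, $|X-\iota|\le\ell^9$.

For the last claim, cut the cycle of trees into arcs with lengths in $[\ell^{30},2\ell^{30}]$ and close up each arc, keeping the same shifts. Outside a negligible event, all these strips are regular. Use their functions $X-\iota$ at $\iota$-distance more than $Cw$ from the cuts, where both the edges and the boundary values agree with those of the original strip. Near the cuts use $\iota$, or the prescribed value on the boundary. Each cut costs at most $C\ell^{21}$. The proof for $Y$ is the same. ∎

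## 3. Renormalization

Everything in this section applies to either network.

### 3.1 Stacks

Let $2\le M\le\ell^{200}$ and $(M\ell)^{30}\le L\le2(M\ell)^{30}$. Cut an $(L,M\ell)$-strip, the *big strip*, into strips $t=0,\dots,M-1$ of height $\ell$, with $L_t$ roots. All strips containing a given boundary level use the same labelling of it. All shifts are independent.

Let $\mathcal M_t$ be the multiset of the numbers of top vertices of the trees in strip $t$. Outside a negligible event, the following hold for every $t$.

- Strip $t$ is regular. Consequently $\delta_t:=L/L_t=1+O(1/\ell)$.
- Given $\mathcal M_t$, irregularity of strip $t$ has negligible probability (by Markov's inequality).
- The empirical variance of $\mathcal M_t$ is $(1+O(\eta))v$ (by Rosenthal's inequality).

Until the end of the proof of Proposition 5, we condition on such multisets and on regularity of these $M$ strips. The strips are then independent.

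Rescale positions on level $t\ell$ by $\delta_t$, for $0\le t\le M$, so that each of these levels has length $L$. Write $\gamma_t,\psi_t,X_t,Y_t$ for the resulting objects in strip $t$, and $\Psi$ for the map $\psi$ of the big strip. Because of the random labels and shifts, the law of $\gamma_t$ modulo $L$ is invariant under composition with translations on either side.

Before conditioning on regularity, the trees are exchangeable. So for $|x|\le L/2$,
$$\operatorname{Cov}(\gamma_t'(0),\gamma_t'(x))=v_t\Big(\frac{(1-|x|/\delta_t)_+}{\delta_t}-\frac1L\Big),\qquad v_t=(1+O(\eta))v.\tag{3}$$
Thus the spectral measure of $\psi_t'-1$ gives mass
$$\frac{v_t}L\operatorname{sinc}^2(\omega\delta_t/2)\operatorname{sinc}^2(\omega w\delta_t/2)\tag{4}$$
to each nonzero $\omega\in(2\pi/L)\mathbb Z$. Conditioning on regularity multiplies nonnegative expectations by at most $1$ plus a negligible amount. It changes polynomially bounded expectations negligibly.

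Let $P_y$ denote both the Poisson kernel $y/(\pi(x^2+y^2))$ and convolution with it, with $P_y\,\mathrm{id}=\mathrm{id}$. Dropping the index $t$, we have three groups of estimates.

**(P1)** $|\psi'-1|\le C\eta$ and $|\gamma(x+r)-\gamma(x)-r|\le C\eta\sqrt{w(|r|+w)}$. The second bound also holds for $\psi$.

**(P2)** $\mathbb E(\psi(r)-\psi(0)-r)^2\le Cv|r|$ and $\mathbb E(\psi'-1)^2\le Cv/w$. Both bounds also hold for $\psi^{-1}$. Moreover $\mathbb E(P_y(\psi'-1))^2\le(1+C\eta)v/(2\pi y)$.

**(P3)** The variable $D=\gamma(r)-\psi(0)-r$ satisfies $\mathbb ED=0$, $\mathbb ED^2\le Cv(|r|+w)$ and $|\mathbb E[\psi'(0)D]|\le Cv$.

Here (P1) is regularity. The last bound in (P2) follows from (4). The bounds for $\psi^{-1}$ follow by the change of variables $x\mapsto\psi(x)$. The remaining bounds hold because the covariance (3) has $L^1$ norm $O(v)$ over a period.

### 3.2 Four fields

Put
$$H=Mh,\qquad s=\frac v{2\pi h}\log M .$$
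Let $b_t$ be the convolution of $\psi_t-\mathrm{id}$ with
$$\mathsf k(r)=\frac1\pi\Big(\frac r{r^2+H^2}-\frac r{r^2+w^2}\Big).$$
The Fourier multiplier of $\mathsf k$ is $i\operatorname{sgn}(\omega)(e^{-w|\omega|}-e^{-H|\omega|})$, so $b_t$ is a truncated Hilbert transform. We will always have $H\ge w$. From (P1) and (4),
$$|b_t'|\le C\eta,\qquad|b_t|\le C\sqrt{wH},\qquad\mathbb Eb_t=0,\qquad\mathbb Eb_t^2\le CvH.\tag{5}$$
The number $\bar b_t:=\mathbb E[b_t\psi_t']$ is the integral of $(e^{-w|\omega|}-e^{-H|\omega|})/|\omega|$ against the spectral measure. By Frullani's integral,
$$\bar b_t=\frac{v_t}\pi\log\frac Hw+O(v)=2h\,(s+O(\eta))\qquad\text{when }s\le1.\tag{6}$$
This is the source of the logarithmic correction.

Define two fields upward and two downward:
$$\begin{aligned}
X_0^+&=\mathrm{id},& X_{t+1}^+&=(P_hX_t^+)\circ\psi_t^{-1},\\
f_0^+&=0,& f_{t+1}^+&=(P_hf_t^++b_t-\bar b_t)\circ\psi_t^{-1},\\
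X_M^-&=\mathrm{id},& X_t^-&=(P_hX_{t+1}^-)\circ\psi_t,\\
f_M^-&=0,& f_t^-&=(P_hf_{t+1}^-)\circ\psi_t+b_t .
\end{aligned}$$
The pair $(X_t^+,f_t^+)$, strip $t$, and the pair $(X_{t+1}^-,f_{t+1}^-)$ are independent. The fields $f_t^\pm$ and the derivatives of $X_t^\pm$ are stationary.

**Lemma 3.** *Suppose $s$ is smaller than a suitable constant. Let $u$ be any of $X_t^\pm-\mathrm{id}$ and $f_t^\pm$. At every point, the gradient of $(x,y)\mapsto P_yu(x)$ is centred and has covariance matrix $\theta I$ with $\theta\le s+C(s^2+\eta)$.*

*Proof.* The two components of the gradient are stationary Hilbert transforms of one another, with zero average over a period. So they are centred, uncorrelated and of equal variance. It remains to bound that variance.

After reversing time if necessary, each recursion has the form
$$u_0=0,\qquad u_{t+1}=(P_hu_t)\circ\phi^{-1}+\zeta .$$
Here $\phi$ is $\psi$ or $\psi^{-1}$ for the current strip. Up to a sign and an additive constant, $\zeta$ is $\beta$ or $\beta\circ\psi^{-1}$, where $\beta$ is $\psi-\mathrm{id}$ or $b$. We claim that
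$$|\zeta'|\le C\eta,\qquad\mathbb E(P_y\zeta')^2\le(1+C\eta)\frac v{2\pi y}.\tag{7}$$
For $\zeta=\beta$ this follows from (P1), (P2) and (5), since the multiplier of $\mathsf k$ has modulus at most $1$. For $\zeta=\beta\circ\psi^{-1}$, use the identity
$$\mathbb E(P_y\zeta')^2=\tfrac12\int\mathbb E(\zeta(r)-\zeta(0))^2P_{2y}''(r)\,dr$$
and change variables. This replaces $\zeta$ by $\beta$, and replaces $P''_{2y}(r)$ by $P_{2y}''(\psi(r)-\psi(0))\psi'(0)\psi'(r)$. The two kernels differ by at most $C\eta y/(y^2+r^2)^2$. As $\mathbb E(\beta(r)-\beta(0))^2\le Cv|r|$, the error is at most $C\eta v/y$. This proves (7).

Let $V_t(y)=\mathbb E(P_yu_t')^2$ and $g=P_hu_t'$. The field $g$ is centred and independent of $(\phi,\zeta)$, so the two terms of $u'_{t+1}$ are uncorrelated. The first term contributes
$$\int\mathbb E[g(0)g(r)]\ \mathbb EP_{2y}(\phi(r)-\phi(0))\,dr$$
to $V_{t+1}(y)$. We have $\mathbb E[\phi(r)-\phi(0)]=r$. So Taylor's formula, (P1) and (P2) give
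$$\big|\mathbb EP_{2y}(\phi(r)-\phi(0))-P_{2y}(r)\big|\le\frac{Cv|r|y}{(y^2+r^2)^2}.$$
The right side has integral $O(v/y)$. Therefore
$$V_{t+1}(y)\le V_t(y+h)+\big(1+C\eta+CV_t(h)\big)\frac v{2\pi y}.$$
Iterating, $V^*=\max_tV_t(h)$ satisfies
$$V^*\le(1+C\eta+CV^*)\frac v{2\pi h}(1+\log M).$$
Since $v/h\le C\eta$, we get $V^*\le s+C(s^2+\eta)$. Finally, $V_{t+1}(y)\le V_{t+1}(0)\le(1+C\eta)V_t(h)+C\eta^2$. ∎

For $X^+$, the lemma and its proof remain valid if $h$ is replaced by any larger number, both in the recursion and in the definition of $s$. We use this in Section 4.

For the rest of this section take
$$M=\lceil\exp(\lambda^{9/10})\rceil,\qquad\varepsilon=s^{3/2}.$$
Then $s\sim\lambda^{-1/10}$, $\eta\le s^2$, and $h(M\ell)=(1+s)H$.

**Lemma 4.** *Fix $t$, $x\in\mathbb R$ and $y\in[0,h]$. Define $x_0,\dots,x_M$ by $x_t=x$ and $x_{k+1}=\psi_k(x_k)$. Conditionally on strip $t$, each of the following has $L^2$ norm at most $C\varepsilon H$:*

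1. *$P_yf_t^+(x)$, $\ P_yf_{t+1}^-(x_{t+1})$ and $b_t(x)$;*
2. *$P_yX_t^+(x)-x_0$ and $P_yX_{t+1}^-(x_{t+1})-x_M$;*
3. *$\Psi(x_0)-x_M$.*

*Proof.* (1) By a change of variables,
$$\mathbb E(f_{k+1}^+)^2=\mathbb E[(P_hf_k^++b_k-\bar b_k)^2\psi_k']\le\mathbb E(f_k^+)^2+CvH .$$
The cross term vanishes by independence and the definition of $\bar b_k$. Likewise $\mathbb E(f_k^-)^2\le\mathbb E(f_{k+1}^-)^2+CvH$. Now use $MvH=2\pi H^2/\lambda$, and use (5) for $b_t$.

For the other two parts, recentre the maps:
$$\hat\gamma_k=\gamma_k(x_k+\cdot)-x_{k+1},\qquad\hat\psi_k=\psi_k(x_k+\cdot)-x_{k+1}.$$
By translation invariance on both sides, these are independent for different $k$. For $k>t$, $\hat\gamma_k$ has the law of $\gamma_k-\psi_k(0)$. For $k<t$ it has this law weighted by $\psi_k'(0)$, as one sees by averaging over $x_{k+1}$.

(2) We treat $X^+$. The argument uses only estimates that also hold for $\psi^{-1}$, so it applies to $X^-$ as well.

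Let $k<t$, and let $\nu$ be the spectral measure of $\psi_k'-1$. By the first two bounds in (P2), $\nu([-\omega,\omega])\le Cv\omega$ and $\nu(\mathbb R)\le Cv/h$. Hence
$$e(r):=\mathbb E\hat\psi_k(r)-r=\int\frac{\sin\omega r}\omega\,\nu(d\omega)$$
is odd and satisfies $|e(r)|\le Cv\log(2+|r|/h)$.

Put $N_k=(P_{(t-k)h}X_k^+)(x_k)$, so that $N_0=x_0$ and $N_t=X_t^+(x)$. The last increment is zero. For the others, put $z=(t-k-1)h$ and $g(r)=(P_hX_k^+)'(x_k+r)$. Fubini's theorem gives
$$N_{k+1}-N_k=-\int g(r)\int_r^{\hat\psi_k(r)}P_z(u)\,du\,dr .$$
The field $g$ is determined by $\hat\psi_0,\dots,\hat\psi_{k-1}$. Since $x_k$ is independent of the strips below $k$, Lemma 3 gives $\|g(r)-1\|_2\le C\sqrt s$. So the increment has $L^2$ norm at most
$$C\int P_z(r)\sqrt{v|r|}\,dr\le C\sqrt{vH}.$$

By Taylor's formula, its conditional mean given $\hat\psi_0,\dots,\hat\psi_{k-1}$ is $-\int gP_ze$, up to an error of norm $O(v)$. As $e$ is odd, we may replace $g$ by $g-1$ in this integral. The conditional mean therefore has norm at most $Cv+C\sqrt s\,v\log M\le C\varepsilon h$.

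The martingale parts of the increments are orthogonal. Hence $\|N_t-N_0\|_2\le C\sqrt{MvH}+C\varepsilon H\le C\varepsilon H$. Applying $P_y$ costs at most $Ch$, by Lemma 3.

(3) Let $w'=w(M\ell)\le C\lambda^{1/2}H$. By monotonicity, the map $\gamma$ of the big strip lies between the two compositions of the maps $\gamma_k(\cdot\pm4)\pm4$. So it suffices to bound $r_M-r_0$, where $|r_0|\le w'/2$ and
$$r_{k+1}=\hat\gamma_k(r_k\pm4)\pm4 ,$$
and then to average over $r_0$.

For $k\ne t$, (P3) shows that the increment has conditional mean $O(v)$ and conditional second moment at most $Cv(|r_k|+w)$. For $k=t$, (P1) bounds its square by $Cw(|r_t|+w)$, and $w\le Mv$. Thus $\Delta=\max_k\|r_k-r_0\|_2$ satisfies
$$\Delta\le CMv+C\sqrt{Mv(w'+\Delta)}.$$
It follows that $\Delta\le C\lambda^{-1/4}H\le C\varepsilon H$. ∎

### 3.3 The recursion

Fix a large $\ell_0$, and let $\ell_{n+1}=\lceil\exp((\log\ell_n)^{9/10})\rceil\,\ell_n$.

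**Proposition 5.** *For each network, $a_X(\ell_n)$ and $a_Y(\ell_n)$ converge to a common finite limit. If $K$ is the limit for the primal network, then $h(\ell)\kappa(\ell)\to K$ as $\ell\to\infty$.*

*Proof.* Choose smooth $\chi_1,\chi_2:[0,1]\to[0,1]$ that equal $1/2$ on $[\varepsilon,1-\varepsilon]$ and have derivatives $O(1/\varepsilon)$, with $\chi_1(0)=\chi_2(0)=\chi_2(1)=0$ and $\chi_1(1)=1$. Let
$$y_0=0,\qquad y_{t+1}=y_t+h+\chi_2\big(\tfrac{t+1}M\big)\bar b_t .$$
By (6), $y_M=(1+O(\varepsilon))\,h(M\ell)$.

For $(x,y)\in\mathbb R\times[0,h]$, evaluate $\chi_1,\chi_2$ at $(th+y)/H$ and define
$$\begin{aligned}
\Phi_t^1(x,y)&=(1-\chi_1)\,P_yX_t^+(x)+\chi_1\,\Psi^{-1}\big(P_{h-y}X_{t+1}^-(\psi_t(x))\big),\\
\Phi_t^2(x,y)&=y_t+y+\chi_2\,\big[P_yf_t^+(x)+b_t(x)+P_{h-y}f_{t+1}^-(\psi_t(x))\big].
\end{aligned}$$
We use these on the event $\Omega$ that the big strip is regular, where $|\Psi'-1|\le C\eta$.

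The four recursions give $\Phi_t^i(x,h)=\Phi_{t+1}^i(\psi_t(x),0)$. So the functions $\Phi_t^i(X_t,Y_t)$ agree on common levels and define two functions on the big strip. The first has the boundary values required of $X$. The second is $0$ on the bottom and $y_M$ on the top, so a multiple $1+O(\varepsilon)$ of it has the boundary values required of $Y$.

Suppose that $\chi_1=\chi_2=1/2$ throughout strip $t$, and condition on that strip. On $\Omega$, at each point $(x,y)$,
$$\nabla\Phi_t^i=e_i+\tfrac12A^++\tfrac12A^-+O_{L^2}(\eta).$$
Here $e_1,e_2$ is the standard basis, and $A^\pm$ are independent gradients of the kind described in Lemma 3. Therefore, for every $z=(z_1,z_2)\in\mathbb R^2$,
$$\mathbb E\big[(z\cdot\nabla\Phi_t^i)^2\,1_\Omega\ \big|\ \text{strip }t\big]\le z_i^2+\big(\tfrac s2+Cs^2\big)|z|^2.\tag{8}$$
In the remaining $O(\varepsilon M)$ strips the left side is at most $C|z|^2$. Indeed, the derivatives of the cutoffs are $O(1/(\varepsilon H))$, and by Lemma 4 they multiply terms of norm $O(\varepsilon H)$.

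For each edge of strip $t$, integrate these bounds along the segment joining the images of its endpoints under $(X_t,Y_t)$. This segment is determined by strip $t$. Sum over edges and strips, remove the conditioning of Section 3.1, and apply Lemma 2. The excluded event contributes negligibly, since the minimal energies are polynomially bounded. With $a=a_X+a_Y$, we obtain
$$(1+s)\,a_X(M\ell)\le a_X(\ell)+\tfrac s2\,a(\ell)+Cs^{3/2}(a(\ell)+1),\tag{9}$$
and the same inequality for $a_Y$.

Along $(\ell_n)$ we have $\log\ell_n\asymp n^{10}$, so $s_n\asymp1/n$. Adding the two inequalities gives
$$a(\ell_{n+1})+1\le(1+Cs_n^{3/2})(a(\ell_n)+1).$$
Hence $a(\ell_n)$ converges to a finite limit $2K$. Since $\sum s_n=\infty$, (9) now gives $\limsup a_X(\ell_n)\le K$, and similarly for $a_Y$. So both converge to $K$.

For the primal network, Lemma 1 gives $a_Y=h\kappa+o(1)$. If $\ell_n\le\ell<\ell_{n+1}$, the second part of Lemma 1 compares $\ell$ with $\ell_{n-1}$ and with $\ell_{n+2}$. Since $\log\ell_{n+1}\sim\log\ell_n$, the last assertion follows. ∎

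## 4. Conductances of strips and blocks

In this section $\ell'$ is the largest $\ell_n\le\ell^{1/100}$, so that $\log\ell'\sim\frac1{100}\log\ell$. For an $(L,\ell)$-strip, let $\mathcal G(A)$ be the event that every level has size in $[L/A,AL]$.

**Lemma 6.** *For $\ell\le L\le2\ell^3$, we have $\|(\mathsf C+\mathsf C^*)1_{\mathcal G(4)}\|_2\le CL/h(\ell)$.*

*Proof.* Consider $M=\lfloor\ell/\ell'\rfloor$ consecutive strips of height $\ell'$, with conductances $\mathsf C_t$. Concatenating potentials gives $\mathsf C\le M^{-2}\sum_t\mathsf C_t$. Multiply $\mathsf C_t$ by the indicator that its own levels have sizes in $[L/4,4L]$. The product is at most $CL/\ell'$, by (1). Its conditional mean given the lower strips is at most $CL/h(\ell')$, by Lemma 2 and Proposition 5. By orthogonality of martingale differences, the sum has norm at most $CML/h(\ell')+C\sqrt M\,L/\ell'$. This gives the claim for $\mathsf C$, and the proof for $\mathsf C^*$ is the same. ∎

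A block of consecutive trees of height $\ell$ is *good* if it contains two rails, in distinct trees, such that the primal subgraph $B$ between them (rails included) has both of these properties:

- the conductance in $B$ between the two rails is at most $1$;
- the resistance in $B$ between bottom and top is at most $1$.

We call $B$ a *good region*. Goodness depends only on the trees of the block.

**Lemma 7.** *For large $\ell$ there is $W\asymp h(\ell)$ such that a block of $W$ trees is good with probability at least $1/2$. Consequently $K>0$.*

*Proof.* Use a stack of $M=\lceil\ell/\ell'\rceil$ strips of height $\ell'$, as in Section 3.1. In this proof $v,w$ refer to $\ell'$. Replace $h$ by $A_1h(\ell')$, with the constant $A_1$ large enough for Lemma 3 to apply to $X^+$. Then $H=Mh\asymp h(\ell)$.

In either network, define $\Phi=(P_{A_1Y_t}X_t^+)(X_t)$ on strip $t$. These definitions agree on common levels. Integrating along edges as in Proposition 5 shows that $\Phi$ has expected energy at most $CLH$, off the negligible excluded event. By cyclic symmetry, the edges belonging to any given $W$ consecutive trees of the big strip carry expected energy at most $CWH$.

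Next we compare $\Phi$ with the genealogy. Fix $a\in\mathbb R$. Since $P_yX_t^+$ is increasing, we can define $q_t(y)$ by $(P_yX_t^+)(q_t(y))=a$. Then $q_{t+1}(0)=\psi_t(q_t(h))$. The law of $q_t'(y)$ does not depend on $a$. Averaging over $a$ and changing variables gives
$$\mathbb E|q_t'(y)|=\mathbb E|\partial_yP_yX_t^+|\le C .$$

Let $A$ be a large constant. Put $z_0=a\pm AH$ and $z_{t+1}=\gamma_t^0(z_t)$, so that $z_t$ follows the genealogy. Set
$$\Delta=\sup_{t,y}|z_t-q_t(y)-(z_0-a)|.$$
Within the strips, $z_t-q_t(y)$ has expected total variation at most $CH$. By (P3), its jump from strip $t$ to strip $t+1$ has conditional mean $O(1)$ and conditional second moment at most $Cv(|z_t-q_t(h)|+w)$. Doob's inequality gives
$$\mathbb E\Delta\le CH+C\sqrt{Mv(AH+w+\mathbb E\Delta)}.$$
As $Mv=o(H)$, we get $\mathbb E\Delta\le CH$ for large $\ell$, with $C$ independent of $A$.

Apply this with $(a,z_0)=(2AH,AH)$ and with $(a,z_0)=(3AH,4AH)$. By Lemma 2, $X_t$ is within $C(\ell')^9=o(H)$ of the position of the ancestor at the bottom of strip $t$. So with probability at least $1-C/A$,

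- $\Phi\le2AH$ on the trees rooted in $[0,AH-1]$;
- $\Phi\ge3AH$ on the trees rooted in $[4AH,5AH]$.

The same holds on the incident dual vertices. By (2), both ranges contain a rail with probability tending to $1$.

Take $W=5AH$. Clip $\Phi$ to $[2AH,3AH]$ and divide by $AH$. The expected energy between the two rails is at most $C/A$. In the primal network, this bounds the conductance between the rails. In the dual network, the rotated gradient is a unit flow in $B$ from bottom to top, so it bounds the resistance. Markov's inequality proves the first claim for large $A$.

Disjoint good blocks conduct in parallel, so $\kappa(\ell)\ge1/(2W)$. Hence $K>0$. ∎

## 5. Strips of circumference comparable to $h$

The *mass* of a path is the total conductance at its starting point, times the probability that the walk follows the path. So $\mathsf C$ is the total mass of paths from bottom to top that visit neither in between.

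**Lemma 8.** *On the universal cover, let a set $I$ of roots lie to the left of disjoint good regions $B_1,\dots,B_k$, in that order, with $k\ge2$. Let $\pi$ be the right rail of $B_k$. The paths from $I$ stopped on $\pi$, with no intermediate visit to the top or bottom, have total mass at most $C2^{-k/4}$.*

*Proof.* We may also kill the walk on a rail arbitrarily far to the left, so that the domain is finite. Let $u$ be harmonic, equal to $1$ on $\pi$ and to $0$ on the rest of the boundary. Let $E_j$ be its energy in $B_j$ and to the left of $B_j$, and let $m_j=\max_{B_j}u$. Choose $\chi_j$ with values in $[0,1]$, equal to $1$ up to the left rail of $B_j$ and to $0$ from its right rail on, with $\mathcal E(\chi_j)\le1$.

Harmonicity gives $\mathcal E(u,\chi_j^2u)=0$, and therefore
$$E_{j-1}\le\mathcal E(\chi_ju)=\sum_{xy}c_{xy}\,u(x)u(y)(\chi_j(x)-\chi_j(y))^2\le m_j^2 .$$
In particular $E_{k-1}\le1$.

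By the maximum principle, some path from $B_j$ to $\pi$ has $u\ge m_j$ throughout. It meets every bottom-to-top path in $B_{j+1}$. If $j+1<k$, then $u=0$ on the bottom of $B_{j+1}$, and the resistance bound gives $\mathcal E(u;B_{j+1})\ge m_j^2$. Thus $E_{j+1}\ge2E_{j-1}$, and so $E_1\le C2^{-k/2}$.

The mass in question is the current of $u$ into $I$. This is at most $-\mathcal E(u,\chi_1)\le\sqrt{E_1}$. ∎

**Lemma 9.** *Uniformly for $L\ge Ch$, as $\ell\to\infty$,*
$$\Big|\frac hL\,\mathbb E\mathsf C-K\Big|\le Ce^{-cL/h}+o(1).$$

*Proof.* Let $Ch\le N\le\ell^3$, $L\in[N,2N]$ and $Q=N/h$. For a root $i$, take a rail in the farthest tree on each side of $i$ that lies within distance $N/3$ and has one. Let $\varphi_i$ be the mass of the bottom-to-top paths from $i$ that touch neither rail, with $\varphi_i=0$ if a rail is missing. This depends only on the trees within distance $N/3$. So $\mathbb E\varphi_i$ does not depend on $L\in[N,2N]$. Clearly $\sum_i\varphi_i\le\mathsf C$.

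By Lemma 7 and independence, outside an event of probability $Ce^{-cQ}$, every arc of $N/10$ trees contains $cQ$ disjoint good blocks. Suppose this holds, and cover the roots by boundedly many arcs $I$ of length $N/20$. The rails of any $i\in I$ are at distance at least $N/3-N/10$ from $i$. A path that touches one must therefore cross an arc of length $N/10$ adjacent to $I$. Lemma 8 and its mirror image give $\mathsf C-\sum_i\varphi_i\le Ce^{-cQ}$.

The exceptional event contributes at most $Ce^{-cQ}$ to $\mathbb E\mathsf C$, by Cauchy–Schwarz. Here we use Lemma 6 on $\mathcal G(4)$, and (1) and (2) off it.

So $\frac hL\mathbb E\mathsf C$ varies by at most $Ce^{-cN/h}$ over $L\in[N,2N]$. Sum over dyadic $N$ up to $\ell^3$. For $L\ge\ell^3$, apply Lemma 1 and Proposition 5. ∎

We also need a deterministic complement to the series inequality $R[t_0,t_m]\ge\sum_iR[t_{i-1},t_i]$. Write $\mathsf C^*[s,t]$ for the dual conductance between levels $s$ and $t$.

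**Lemma 10.** *Let $t_0<\dots<t_m$ be nonempty levels. Let $t_i<t_i'\le t_{i+1}$ for $0<i<m$, and $t_m'=t_m$. Put*
$$A=\sum_{i=1}^mR[t_{i-1},t_i'],\qquad B=\sum_{i=1}^{m-1}\mathsf C^*[t_i,t_i'].$$
*Then $R=R[t_0,t_m]$ satisfies $R\le A+\sqrt{RB}$. In particular $R\le2A+B$.*

*Proof.* Let $f$ be the voltage of the unit current, equal to $0$ on level $t_0$ and to $R$ on level $t_m$. Each level cut of the dual potential in $[t_i,t_i']$ corresponds to a set of primal edges that contains a cycle winding around the strip. By the coarea formula and Cauchy–Schwarz, one such cycle $\Gamma_i$ satisfies
$$\sum_{e\in\Gamma_i}|\nabla f(e)|\le\big(\mathsf C^*[t_i,t_i']\ \mathcal E(f;[t_i,t_i'])\big)^{1/2}.\tag{10}$$
So the oscillations of $f$ on these cycles sum to at most $\sqrt{RB}$.

Let $\Gamma_0$ and $\Gamma_m$ be the two extreme levels. Suppose that $d=\min_{\Gamma_i}f-\max_{\Gamma_{i-1}}f$ is positive, and clip $f$ between these two values. The clipped function has energy at most $d$, because the current is $1$. By the maximum principle it is constant on level $t_{i-1}$ and on level $t_i'$, with values differing by $d$. Hence $d\le R[t_{i-1},t_i']$. Summing these drops and the oscillations proves the lemma. ∎

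**Proposition 11.** *If $\ell\to\infty$ and $L/h(\ell)\to q\in(0,\infty)$, then $\mathsf C\to Kq$ in probability, and $\mathbb E[\mathsf C^{-3/2};\mathcal G(2)]$ stays bounded.*

*Proof.* Constants here may depend on $q$. All level sizes are $(1+o(1))L$ in probability. By (1) and (2), the complement of $\mathcal G(2)$ contributes $o(1)$ to the expected conductances below.

*The mean.* Fix a large $N$ and cut the strip into $N$ strips of equal height, up to rounding. Let $u$ equal $i$ on the $i$-th dividing level, for $0\le i\le N$, and be harmonic elsewhere. For $0<i<N$, let $u_i$ be obtained from $u$ by dropping the constraint on the $i$-th dividing level. Lemma 9, applied to single and double strips, gives
$$\mathbb E\,\mathcal E(u)=KqN^2+O(e^{-cN})+o(1),$$
$$\mathbb E\,\mathcal E(u-u_i)=\mathbb E[\mathcal E(u)-\mathcal E(u_i)]\le Ce^{-cN}+o(1).$$

Let $u^\circ$ be harmonic in the whole strip with boundary values $0$ and $N$. Put $\xi=u-u^\circ$. Then $|\xi|\le N$ and $\mathcal E(\xi)=\mathcal E(u)-N^2\mathsf C$.

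The functions $\chi_i=(1-|u-i|)_+$ sum to $1$. The product $\chi_i\xi$ vanishes on the top, on the bottom, and on every dividing level other than the $i$-th. Hence
$$\mathcal E(\xi)=\sum_{i=0}^N\mathcal E(u,\chi_i\xi)=\sum_{i=1}^{N-1}\mathcal E(u-u_i,\chi_i\xi)\le(N+1)\,\mathcal E(u)^{1/2}\sum_{i=1}^{N-1}\mathcal E(u-u_i)^{1/2}.$$
So $\mathbb E\,\mathcal E(\xi)\le Ce^{-cN}+o(1)$. Letting $\ell\to\infty$ and then $N\to\infty$ gives $\mathbb E\mathsf C\to Kq$.

*Concentration.* Continue the trees for $\ell$ more levels. Let $\mathsf C'$ be the conductance of the new strip and $\mathsf C''$ that of the union. The series inequality gives
$$\frac{(\mathsf C-\mathsf C')^2}{4(\mathsf C+\mathsf C')}\le\frac{\mathsf C+\mathsf C'}4-\mathsf C'' .$$
The mean of the right side tends to $0$, so $\mathbb E|\mathsf C-\mathsf C'|\to0$. The conditional mean of $\mathsf C'$ given the lower strip tends to $Kq$ in probability. Hence so does $\mathsf C$.

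*Moments.* On $\mathcal G(2)$ there is a rail, so $1/\mathsf C\le\ell$. For large $x\le\ell$, cut the strip into $N=\lceil(\log x)^2\rceil$ strips and apply Lemma 10 with $t_i'=t_{i+1}$. Except with probability $Ne^{-cN}$, each strip appearing in $A$ contains a good block, and then $A\le N$. Lemma 6 gives $\|B1_{\mathcal G(2)}\|_2\le CN^2$. Therefore
$$\mathbb P(1/\mathsf C>x,\ \mathcal G(2))\le Ne^{-cN}+CN^4/x^2,$$
which gives the moment bound. ∎

## 6. Resistance in the infinite graph

Put $\Lambda_r=\dfrac{\sigma^2}{2\pi K}\log r$.

**Proposition 12.** *Part (a) of the Theorem holds. In addition, for $0<a<b$,*
$$\frac{R[ar,br]}{\Lambda_r}-\sum_{ar\le t<br}\frac1{Z_t}\longrightarrow0\quad\text{in probability},\tag{11}$$
*and*
$$\max_{j\ge 1:\ 2^j\le2\sqrt r}2^{-j/2}R[2^{-j}r,r]=O_{\mathbb P}(\log r).\tag{12}$$

*Proof.* Let $J[s,t]=\sum_{s\le u<t}\Lambda_u/Z_u$. Fix an integer $m\ge20$. Starting from $t_0=0$, let $l_k$ be the least integer with $h(l_k)\ge Z_{t_k}$, and set
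$$t_{k+1}=t_k+ml_k,\qquad t_k'=t_k+l_k,\qquad t_k^+=t_k+(m+2)l_k .$$
Let $\mathcal G_k$ be the event that $|Z_t/Z_{t_k}-1|\le1/m$ for all $t\in[t_k,t_k^+]$. On this event $t_{k+1}'\le t_k^+\le t_{k+2}$.

By (F1) and (2), $\mathcal G_k$ fails with conditional probability at most $CZ_{t_k}^{-c}$, with constants depending on $m$. By (F2), each dyadic range of heights contains only polylogarithmically many $t_k$, so these bounds are summable. Almost surely, then, for all large $k$ the event $\mathcal G_k$ holds and
$$J[t_k,t_{k+1}]=(1+O(1/m))\,m/K.\tag{13}$$

Consider
$$A_k=R[t_k,t_{k+1}]1_{\mathcal G_k},\qquad A_k^+=R[t_k,t_k^+]1_{\mathcal G_k},\qquad B_k=\mathsf C^*[t_k,t_k']1_{\mathcal G_k}.$$
Condition on the first $t_k$ levels. By (F1), Proposition 11 and Lemma 6, these variables have bounded conditional moments of order $3/2$. The conditional means of $A_k$ and $A_k^+$ tend to $m/K$ and $(m+2)/K$. That of $B_k$ is eventually at most a constant independent of $m$.

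All three variables are determined by the first $t_{k+2}$ levels. So the martingale strong law applies, separately to even and odd $k$. The series inequality, Lemma 10 and (13) then show that every limit point of $R[0,r]/J[1,r]$ is $1+O(m^{-1/2})$. Since $m$ is arbitrary, $R[0,r]\sim J[1,r]$ almost surely.

To evaluate $J$, let $\bar\xi$ be the average of $z$ independent samples from $\mu$. Given $Z_t=z$, the increment $\log Z_{t+1}-\log Z_t$ has mean $\mathbb E[\bar\xi\log\bar\xi]\sim\sigma^2/(2z)$ and second moment $\mathbb E[\bar\xi\log^2\bar\xi]\le\sigma^2/z$. As $Z_t\to\infty$, the martingale convergence theorem forces $\sum1/Z_t=\infty$. The martingale strong law and (F2) then give
$$\frac{\sigma^2}2\sum_{t\le r}\frac1{Z_t}\sim\log Z_r\sim\log r .$$
Summation by parts gives $J[1,r]\sim(\log r)^2/(2\pi K)$. This proves (a).

For (11), restart the martingales at the first $k$ with $t_{k+1}>ar$, noting that $t_{k+1}$ is known at level $t_k$. By (F3), the number of $t_k$ in $[ar,br]$ tends to infinity in probability. The uniform moment bound lets the same argument give $R[ar,br]/J[ar,br]\to1$ in probability. This implies (11).

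For (12), let $I_j$ be the set of $k$ with $t_{k+1}>2^{-j}r$ and $t_k<r$. Membership of $k$ is known at level $t_k$. With probability tending to $1$, for all relevant $j$,
$$R[2^{-j}r,r]\le\sum_{k\in I_j}(2A_k^++B_k),\qquad|I_j|\le2+CJ[2^{-j}r,r].$$
By (F1), $\mathbb EJ[2^{-j}r,r]\le Cj\log r$. Apply Markov's inequality first to $J$ and then to the sum of the first $xj\log r$ terms. On the event above, $R[2^{-j}r,r]$ exceeds $x^2j\log r$ with probability at most $C/x$. Take $x=x_02^{j/8}$ with $x_0$ large, and sum over $j$. ∎

**Proof of (d).** Let $\ell=\lceil r/\log r\rceil$. The strip $[r-\ell,r]$ has $O_{\mathbb P}(r^2/\log r)$ edges. Its dual conductance is $O_{\mathbb P}(1)$, by (F1), (F3) and Lemma 6. The argument for (10), with $|\nabla f|$ replaced by $1$, gives a winding cycle of length $O_{\mathbb P}(r/\sqrt{\log r})$. The ancestral line of every vertex at level $r$ meets this cycle within $\ell$ steps. ∎

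## 7. The random walk

Write $\|f\|^2=\sum_x\deg(x)f(x)^2$, and let $\operatorname{osc}_tf$ be the oscillation of $f$ on level $t$. Since each level is a cycle,
$$\sum_t\frac{(\operatorname{osc}_tf)^2}{Z_t}\le\mathcal E(f).\tag{14}$$

**Lemma 13.** *Let $g$ be the voltage of the unit current from $\rho$ to level $r$, with $g=0$ on and above that level. Then $\|g\|=O_{\mathbb P}(r\log r)$. Given $G$, the mean time for the walk to reach level $r$ is $O_{\mathbb P}(r^2\log r)$.*

*Proof.* By (a), $\max g=\mathcal E(g)=O_{\mathbb P}(\log^2r)$. Consider $t=2^{-j}r\ge\sqrt r$. By Doob's inequality and a union bound,
$$\max_{u\le3t}Z_u\le O_{\mathbb P}(1)\,2^{j/8}t$$
simultaneously for all $j$. So by (14), some level in $[t/2,t]$ has oscillation at most $O_{\mathbb P}(1)2^{j/16}\log r$. The minimum of $g$ on this level is at most $R[t/2,r]$, by the clipping argument of Lemma 10.

By (12) and the maximum principle, $g\le O_{\mathbb P}(1)2^{j/2}\log r$ on all levels from $t$ up. Hence the levels in $[t,2t]$ contribute at most $O_{\mathbb P}(1)2^{-7j/8}r^2\log^2r$ to $\|g\|^2$. The levels below $2\sqrt r$ contribute at most $r^{1+o(1)}$. This proves the first claim.

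The mean hitting time equals $\sum_x\deg(x)g(x)$, so the second claim follows by Cauchy–Schwarz. ∎

**Proof of (b).** By (F3), (11) and Skorokhod's representation theorem, we may fix $\mathcal Z$ and a deterministic sequence of graphs along which
$$\frac{Z_{\lfloor ry\rfloor}}r\to\mathcal Z_y\ \text{ locally uniformly},\qquad\frac{R[ar,br]}{\Lambda_r}\to\int_a^b\frac{dy}{\mathcal Z_y}\ \text{ for all }0<a<b.\tag{15}$$
(Take rational $a,b$ first and use monotonicity.) The sum of the degrees on level $\lfloor ry\rfloor$ is then $(\bar d+o(1))r\mathcal Z_y$. Note that $n_r=\bar d\Lambda_rr^2/2$.

*Step 1: exit from an annulus.* Fix $0<a<b$ and $\alpha\ge0$. Let $\tau$ be the hitting time of level $\lfloor ar\rfloor$ or level $\lfloor br\rfloor$, and put
$$u_r(x)=\mathbf E_x\big[(1+\alpha/n_r)^{-\tau};\ \text{exit at the top}\big].$$
Let $u(y)$ be the corresponding Laplace transform for $\mathcal Y$. We claim that
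$$\max_{|x|=\lfloor ry\rfloor}|u_r(x)-u(y)|\to0\quad\text{in }L^1([a,b],dy).\tag{16}$$
The same proof will apply to exit at the bottom.

Subject to their boundary values, $u_r$ and $u$ are the unique minimizers of
$$I_r(f)=\Lambda_r\Big(\mathcal E(f)+\frac\alpha{n_r}\|f\|^2\Big)\qquad\text{and}\qquad I(f)=\int_a^b(f'^2+2\alpha f^2)\,\mathcal Z_y\,dy,$$
where $I_r$ is restricted to the annulus. Take a fine partition $(y_i)$ of $[a,b]$. Test $I_r$ with the function that equals $u(y_i)$ on level $\lfloor ry_i\rfloor$ and is harmonic in between. By (15), this gives $\limsup I_r(u_r)\le I(u)$.

In particular $\mathcal E(u_r)\to0$. By (14), along a subsequence $\operatorname{osc}_{\lfloor ry\rfloor}u_r\to0$ for almost every $y$, and trivially for $y=a,b$. Between two such heights $y<y'$, the energy of $u_r$ is at least $(d-o(1))_+^2/R[ry,ry']$, where $d$ is the absolute difference of its values at these heights.

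By (15), a further subsequence therefore converges at all such heights to a continuous function $\bar u$ with the right boundary values. Summing the same bound over partitions gives $I(\bar u)\le\liminf I_r(u_r)$. So $\bar u=u$, which proves (16).

*Step 2: paths away from the root.* Choose heights $0<y_0<\dots<y_k$ independently and uniformly from prescribed disjoint intervals. Apply (16) to each annulus $[y_{i-1},y_{i+1}]$. By Fubini's theorem, every subsequence has a further subsequence and a choice of heights for which the Laplace transforms converge, uniformly over starting points on level $\lfloor ry_i\rfloor$. This holds for all $0<i<k$, all rational $\alpha\ge0$ and both exit sides.

Start the walk at any vertex of an interior grid level, and stop it at an extreme grid level. By the strong Markov property, the successive distinct grid levels that it visits, and their hitting times divided by $n_r$, converge in law to those of $\mathcal Y$. Between these times, both processes stay within one mesh length of the last grid point.

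*Step 3: the start.* Choose the grid so that it has an interior point $\delta$ close to $0$. By Lemma 13, the time to reach level $\lfloor\delta r\rfloor$ from $\rho$ is $O_{\mathbb P}(\delta^2n_r)$, uniformly in $\delta$ as $r\to\infty$. The time for $\mathcal Y$ to reach $\delta$ also tends to $0$ with $\delta$. Moreover $\mathcal Y$ does not reach $0$ or $\infty$ in finite time. Letting the mesh and $y_0$ tend to $0$, $y_k\to\infty$, and then $\delta\to0$ proves (b). ∎

**Proof of (c).** Let $r=\lceil\sqrt{n/\log n}\rceil$.

*Lower bound.* By (b), for large $A$ we have $\mathbf P_\rho(|S_n|\le Ar)\ge1/2$ with probability close to $1$. The ball of radius $Ar$ has total degree $O_{\mathbb P}(r^2)$. Reversibility and Cauchy–Schwarz give
$$p_{2n}(\rho,\rho)\ge\frac{\mathbf P_\rho(|S_n|\le Ar)^2}{\sum_{|x|\le Ar}\deg x}.$$
Hence $1/p_{2n}(\rho,\rho)=O_{\mathbb P}(n/\log n)$.

*Upper bound.* Let
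$$u(x)=\sum_{k\ge0}(1-1/n)^k\,\frac{p_k(\rho,x)}{\deg x},\qquad m=\max_{|x|=r}u(x).$$
Then $\sum_x\deg(x)u(x)=n$. By reversibility and the strong Markov property, $u\le g+m$ with $g$ as in Lemma 13, and every level below $r$ contains a vertex where $u\ge m$. The resolvent equation gives $\sum_{y\sim x}(u(x)-u(y))\le2\cdot1_{x=\rho}$. Hence
$$\mathcal E(u\wedge m)\le\mathcal E(u,u\wedge m)\le2m .$$

By (F3), all levels in $[r/2,r]$ have size comparable to $r$, with tight constants. If $u\ge m/2$ throughout half of these levels, then $mr^2=O_{\mathbb P}(n)$. Otherwise $u\wedge m$ oscillates by at least $m/2$ on half of them, and (14) gives $m^2\le O_{\mathbb P}(1)\,m$. In both cases $m=O_{\mathbb P}(\log n)$.

Now $\|u\|^2\le\|u\|\,\|g\|+mn$, so Lemma 13 gives $\|u\|^2=O_{\mathbb P}(n\log n)$. On the other hand, $p_{2k}(\rho,\rho)$ is nonincreasing in $k$, so
$$\deg(\rho)\|u\|^2=\sum_{k\ge0}(k+1)(1-1/n)^kp_k(\rho,\rho)\ge cn^2p_{2n}(\rho,\rho).$$
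Therefore $p_{2n}(\rho,\rho)=O_{\mathbb P}((\log n)/n)$. ∎
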